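\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Eigenfunctions of polygons]{An elementary proof that almost all eigenfunctions of a polygon equidistribute}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Marklof and Rudnick showed that, in any orthonormal basis of Dirichlet eigenfunctions of a rational polygon, a density-one subsequence equidistributes in configuration space. We give a short, self-contained proof which uses neither Teichm\"uller theory nor pseudo-differential operators. It places no condition on the angles.
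\end{abstract}

\maketitle

\section{Introduction}

A basic question in quantum chaos is how much classical ergodicity it takes to spread out the high-energy eigenstates. The billiard in a rational polygon is never ergodic in phase space, and yet Marklof and Rudnick \cite{MR} proved that almost all of its eigenfunctions equidistribute in position. The purpose of this note is to derive their theorem from little more than integration by parts.

By a polygon we mean a bounded connected open set $D\subset\R^2$ whose boundary consists of finitely many disjoint simple closed polygonal curves. Let $\psi_1,\psi_2,\ldots$ be any orthonormal basis of $L^2(D)$ made of real or complex Dirichlet eigenfunctions, $-\Delta\psi_n=E_n\psi_n$, with $E_1\leq E_2\leq\cdots$.

\begin{theorem}\label{main}
For every polygon $D$ and every such basis there is a sequence $n_1<n_2<\cdots$ of density one along which
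\begin{equation}\label{maineq}
\int_A|\psi_{n_j}(x)|^2\,dx\longrightarrow\frac{\area(A)}{\area(D)}
\end{equation}
for all sets $A\subset D$ whose boundary has measure zero.
\end{theorem}

A sequence has density one if it contains all but $o(N)$ of the first $N$ positive integers. Theorem 1 of \cite{MR} is the case of rational $D$.

The proof in \cite{MR} rests on two substantial results. The classical input is the theorem of Kerckhoff, Masur and Smillie \cite{KMS} on directional flows, which is proved by Teichm\"uller dynamics; Vorobets \cite{Vor} gave a constructive treatment which involves counting saddle connections. The quantum input is the local Weyl law and Egorov's theorem for domains with corners, due to Zelditch and Zworski \cite{ZZ}. The recent extension of \cite{MR} by Hippi and Mikkelsen \cite{HM} relies on both inputs too.

We use neither. In \S\ref{sec:polygons} we show that a bounded invariant function of the billiard has constant average over directions. This takes one inequality and one cutoff function. In \S\ref{sec:proof} we produce such an invariant function from the eigenfunctions: it is bounded by Bessel's inequality, and invariant because the probability current of an eigenfunction is divergence-free. No ergodic theorem, wave propagator or spectral asymptotics is needed.

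The closest earlier work on the classical step is OpenAI's proof of ergodicity for irrational triangles \cite{OAI} (see also \cite{OAI2}), which builds on the Fourier analysis of Forni and Moll \cite{FM} and, further back, of Guillemin and Kazhdan \cite{GK}. For triangles, our Proposition~\ref{prop} is contained in \cite[\S5]{OAI}, whose argument makes no use of irrationality. Our Lemma~\ref{energy} is a version of the energy estimate in \cite[\S4]{OAI}, with the same proof. That paper also counts the trajectories passing near a vertex, and exploits the fact that smoothing an $L^2$ function at scale $\eps$ gives a derivative of size $o(1/\eps)$. There, however, the energy estimate only shows that certain gradients are \emph{bounded}. Their vanishing requires a further argument, with a transport equation for a Fourier tail, long orbit averages and two successive weak limits; the consequences for eigenfunctions are then quoted from \cite{ZZ}. The new point here is the cutoff of Lemma~\ref{cutoff}. It makes the right-hand side of the energy estimate tend to \emph{zero}, so that the further argument disappears.

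\subsection*{Remarks}

\begin{enumerate}
\item The cutoff is the familiar logarithmic one which shows that a point in the plane has capacity zero, taken in a metric that is contracted along the flow and expanded across it. This is the deformation underlying \cite{KMS} and Trevi\~no's analytic criterion for ergodicity \cite{Tre}. We need no control of how the deformed surface degenerates.

\item The tools of \S\ref{sec:proof} are also old. We use Husimi functions, and bound them by Bessel's inequality in the manner of Li and Yau \cite{LY}. For approaches to quantum ergodicity through limits of averaged states, see \cite{GL,Zel}.

\item The argument of \S\ref{sec:polygons} applies unchanged to a translation surface with at least one cone point or marked point. There the angle $\theta$ is globally defined, and Proposition~\ref{prop}, applied to $\e^{-\ii k\theta}f$ for all $k$, shows that a bounded invariant function $f$ depends on $\theta$ alone. We thus reprove ergodicity in almost every direction, which is the part of \cite{KMS} that \cite{MR} needs. We do not obtain unique ergodicity.
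\end{enumerate}

\section{Billiards in polygons}\label{sec:polygons}

Glue two copies of $\overline D$ along corresponding sides and remove the vertices. The result is a connected oriented flat surface $M$, on which billiard trajectories become geodesics. We use Euclidean charts, which differ by rotations and translations; a chart across a side is obtained by reflection. If $d(x)$ is the distance from $x$ to the set of vertices, then
\begin{equation}\label{cone}
\area\{d<r\}\leq Cr^2\qquad(r>0).
\end{equation}
Throughout, $C$ stands for constants that depend only on $D$.

The unit tangent bundle $SM$ has local coordinates $(x,\omega)$, where $\omega=(\cos\theta,\sin\theta)$, and carries the measure $d\mu=dx\,d\theta/2\pi$. We regard functions on $M$ as functions on $SM$, and write $\|\cdot\|$ for the norm of $L^2(\mu)$. With $\omega^\perp=(-\sin\theta,\cos\theta)$, the vector fields
\[
X=\omega\cdot\nabla_x,\qquad Y=\omega^\perp\cdot\nabla_x
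\]
are globally defined and commute. Their flows $\Phi^t$ and $\Psi^s$ translate $x$ forwards and sideways, keeping $\omega$ parallel. By unfolding, only countably many directions at a given point lead to a vertex. So both flows are defined almost everywhere for all times, and they preserve $\mu$. We denote the average over directions by
\[
\av{u}(x)=\frac1{2\pi}\int_0^{2\pi}u(x,\omega)\,d\theta .
\]
Derivatives of non-smooth functions are taken in the sense of distributions.

\begin{proposition}\label{prop}
If $f\in L^\infty(SM)$ and $Xf=0$, then $\av f$ is constant almost everywhere.
\end{proposition}

We will approximate $f$ by functions $u$ for which the product $\|Xu\|\,\|Yu\|$ is small. The first lemma explains why this is enough.

\begin{lemma}\label{energy}
If $u\in L^2(SM)$ has compact support and $Xu,Yu\in L^2(SM)$, then
\[
\|\nabla\av u\|^2\leq4\,\|Xu\|\,\|Yu\| .
\]
\end{lemma}

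\begin{proof}
By a partition of unity and mollification we may assume that $u$ is smooth. The operators
\[
\eta_\pm=\tfrac12(X\mp\ii Y)=\tfrac12\e^{\pm\ii\theta}(\partial_{x_1}\mp\ii\partial_{x_2})
\]
commute, and $\eta_+^*=-\eta_-$. Hence $\|\eta_+w\|=\|\eta_-w\|$ for all $w\in C_c^\infty(SM)$. Write $u=\sum_{k\in\Z}u_k$, where $u_k$ is a multiple of $\e^{\ii k\theta}$ on each fibre; this decomposition does not depend on the chart. Put $\beta_k=\|\eta_+u_k\|^2=\|\eta_-u_k\|^2$. Since
\[
(Xu)_k=\eta_+u_{k-1}+\eta_-u_{k+1},\qquad
-\ii(Yu)_k=\eta_+u_{k-1}-\eta_-u_{k+1},
\]
the real part of the inner product of these two functions is $\beta_{k-1}-\beta_{k+1}$. Thus
\[
\beta_{k-1}-\beta_{k+1}\leq\|(Xu)_k\|\,\|(Yu)_k\| .
\]
We have $\beta_k\to0$, because $\sum_k\beta_k=\|\eta_+u\|^2$. Summing over $k=1,3,5,\ldots$ and using Cauchy--Schwarz, we get $\beta_0\leq\|Xu\|\,\|Yu\|$. Finally $u_0=\av u$, and $4\beta_0=2\|\eta_+u_0\|^2+2\|\eta_-u_0\|^2=\|\nabla u_0\|^2$.
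\end{proof}

The second lemma says that the vertices can be cut out at little cost to this product.

\begin{lemma}\label{cutoff}
For all $L\in\N$ and $T\geq1$ there is a Lipschitz function $\chi:SM\to[0,1]$, supported in the compact set $\{d\geq\e^{-2L}/T\}$, such that
\[
\|1-\chi\|\leq C\e^{-L},\qquad
\|X\chi\|\leq\frac{C}{T\sqrt L},\qquad
\|Y\chi\|\leq\frac{CT}{\sqrt L}.
\]
\end{lemma}

\begin{proof}
For $p=(x,\omega)$, let $R(p)$ be the supremum of those $r$ for which the map $(t,s)\mapsto x+t\omega+s\omega^\perp$, defined near $(0,0)$ in a chart, extends to a local isometry from the rectangle
\[
|t|<rT,\qquad|s|<r/T
\]
into $M$. The image is allowed to overlap itself. The rectangle contains the disc of radius $r/T$ about the origin, so $0<R(p)\leq Td(x)$.

If we shift the rectangle by $(t,s)$ and reduce $r$ by $|t|/T+T|s|$, it stays inside the original one. The same is true if we turn it by an angle $\alpha$ and divide $r$ by $1+T^2|\alpha|$. Therefore $R$ is locally Lipschitz, and almost everywhere
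\begin{equation}\label{lip}
|XR|\leq1/T,\qquad|YR|\leq T .
\end{equation}

We claim that, uniformly in $T$,
\begin{equation}\label{quad}
\mu\{R<r\}\leq Cr^2 .
\end{equation}
Let $p$ have a trajectory defined for all times. If $d(\Phi^tp)\geq r/T$ whenever $|t|\leq rT$, then sending $(t,s)$ to the base point of $\Psi^s\Phi^tp$ gives the required local isometry, and $R(p)\geq r$. So if $R(p)<r$, the trajectory enters $\{d<r/T\}$ at some time $|t|\leq rT$. It then spends time at least $2r/T$ in $\{d<2r/T\}$ during the interval $[-2rT,2rT]$. Integrating over $p$ and using the invariance of $\mu$, we find
\[
\frac{2r}{T}\,\mu\{R<r\}\leq4rT\,\mu\{d<2r/T\},
\]
and \eqref{quad} follows from \eqref{cone}.

Now put
\[
\chi=\begin{cases}
0&\text{if }R\leq\e^{-2L},\\
2+L^{-1}\log R&\text{if }\e^{-2L}<R<\e^{-L},\\
1&\text{if }R\geq\e^{-L}.
\end{cases}
\]
The support is as stated because $R\leq Td$, and \eqref{quad} gives the bound on $\|1-\chi\|$. By \eqref{lip}, both $T|X\chi|$ and $|Y\chi|/T$ are at most $1/(LR)$ in the middle region, and they vanish almost everywhere outside it. That region is covered by the $L$ shells $\e^{-k-1}\leq R<\e^{-k}$ with $L\leq k<2L$, and by \eqref{quad} the integral of $R^{-2}$ over each shell is at most $C$. Hence $T^2\|X\chi\|^2$ and $\|Y\chi\|^2/T^2$ are at most $C/L$.
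\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
We may assume $|f|\leq1$. Since $\Psi^s$ preserves $\mu$ and $C_c(SM)$ is dense in $L^2$, we have $\|f\circ\Psi^s-f\|\to0$ as $s\to0$. Given $L\in\N$, we can therefore choose $T\geq1$ so large that
\begin{equation}\label{choice}
\|f\circ\Psi^s-f\|\leq\frac{\e^{-2L}}{\sqrt L}
\qquad\text{for }|s|\leq\eps:=\frac{\e^{-2L}}{2T}.
\end{equation}
Take $\chi$ from Lemma~\ref{cutoff}, and set
\[
v=\frac1{2\eps}\int_{-\eps}^{\eps}f\circ\Psi^s\,ds,\qquad u=\chi v .
\]
The open set $\{d>\eps\}$ contains the support of $\chi$. On this set the maps $\Psi^s$ with $|s|\leq\eps$ are everywhere defined, smooth, and preserve $X$. So there we have
\[
|v|\leq1,\qquad Xv=0,\qquad Yv=\frac{f\circ\Psi^{\eps}-f\circ\Psi^{-\eps}}{2\eps}.
\]
By \eqref{choice}, $\|v-f\|\leq\e^{-2L}$ and $\|\chi\,Yv\|\leq2T/\sqrt L$. Lemma~\ref{cutoff} and the product rule now give
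\[
\|u-f\|\leq C\e^{-L},\qquad\|Xu\|\leq\frac C{T\sqrt L},\qquad\|Yu\|\leq\frac{CT}{\sqrt L}.
\]
The factors of $T$ cancel in Lemma~\ref{energy}, leaving $\|\nabla\av u\|^2\leq C/L$. As $L\to\infty$ we have $\av u\to\av f$ in $L^2$, and so $\nabla\av f=0$. Since $M$ is connected, $\av f$ is constant.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

As usual, it is enough to treat one observable at a time, on average over $n$.

\begin{theorem}\label{mean}
If $a\in L^1(D)$ is real and $\int_Da\,dx=0$, then
\[
S_N(a):=\frac1N\sum_{n\leq N}\Big|\int_Da\,|\psi_n|^2\,dx\Big|\longrightarrow0\qquad(N\to\infty).
\]
\end{theorem}

To deduce Theorem~\ref{main}, choose a sequence $a_1,a_2,\ldots$ which is uniformly dense among the continuous functions $\overline D\to[-1,1]$ of mean zero, and put $\delta_n=\sum_k2^{-k}\big|\int_Da_k|\psi_n|^2dx\big|$. By Theorem~\ref{mean} and dominated convergence, the numbers $\sigma_n=\sup_{N\geq n}\frac1N\sum_{m\leq N}\delta_m$ decrease to zero. At most $N\sqrt{\sigma_N}$ of the indices $n\leq N$ have $\delta_n>\sqrt{\sigma_n}$, so those with $\delta_n\leq\sqrt{\sigma_n}$ form a sequence of density one. Along it $\delta_n\to0$, and hence the probability measures $|\psi_n|^2dx$ converge weakly to $dx/\area(D)$ on $\overline D$. The portmanteau theorem gives \eqref{maineq}.

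For Theorem~\ref{mean} we need two crude bounds:
\begin{equation}\label{crude}
E_N\leq CN,\qquad\sum_{n\leq N}|\psi_n(x)|^2\leq CN .
\end{equation}
The first follows from the min--max principle, by comparison with a square inside $D$. For the second, recall that by the maximum principle the Dirichlet heat kernel is at most that of the plane. Thus $\sum_n\e^{-tE_n}|\psi_n(x)|^2\leq1/(4\pi t)$, and we take $t=1/N$.

\begin{proof}[Proof of Theorem~\ref{mean}]
By \eqref{crude}, the seminorms $S_N$ satisfy $S_N(a)\leq C\|a\|_{L^1}$. We may therefore assume that $a$ is continuous, with compact support $K\subset D$. Choose signs $c_n=\pm1$ so that
\[
S_N(a)=\frac1N\sum_{n\leq N}c_n\int_Da\,|\psi_n|^2\,dx .
\]

Identify $D$ with one sheet of $M$, and extend $\psi_n$ to the other sheet as $-\psi_n$. By the reflection principle the extended functions are smooth solutions of $-\Delta\psi_n=E_n\psi_n$ on $M$. They are orthogonal in $L^2(M)$, with squared norm $2$.

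Fix once and for all a real radial function $g\in C_c^\infty(\R^2)$, supported in the unit disc, with $\int g^2=1$. Put $\lambda=\sqrt N$ and $g_N(z)=\lambda^{1/2}g(\lambda^{1/2}z)$, so that
\[
\int g_N^2\,dz=1,\qquad\int|\nabla g_N|^2\,dz\leq C\lambda .
\]
Let $M_N$ be the set of centres of embedded Euclidean discs in $M$ of radius greater than $\lambda^{-1/2}$. These open sets increase to $M$. For $n\leq N$, $x\in M_N$ and a tangent vector $\xi$ at $x$, define the windowed Fourier transform
\begin{equation}\label{W}
W_n(x,\xi)=\int\psi_n(x+z)\,g_N(z)\,\e^{-\ii\lambda\xi\cdot z}\,dz .
\end{equation}
As $g$ is radial, this does not depend on the chart. Fix $b>0$, and let
\[
f_N(x,\omega)=\sum_{n\leq N}c_n\int_0^b|W_n(x,s\omega)|^2\,s\,ds
\]
for $x\in M_N$, with $f_N=0$ on the rest of $SM$. The key facts, proved below, are
\begin{equation}\label{key}
|f_N|\leq b^2,\qquad Xf_N\to0\ \text{ in distributions as }N\to\infty .
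\end{equation}
They show that every subsequence of $(f_N)$ has a further subsequence converging weak-$*$ in $L^\infty(SM)$ to some $f$ with $Xf=0$. By Proposition~\ref{prop}, $\av f$ is constant, so $\int_Da\av f\,dx=0$. Hence
\begin{equation}\label{zero}
\sum_{n\leq N}c_n\int_Da(x)\int_{|\xi|<b}|W_n(x,\xi)|^2\,d\xi\,dx
=2\pi\int_Da\av{f_N}\,dx\longrightarrow0 .
\end{equation}

It remains to compare the left-hand side with $S_N(a)$. Let $N$ be so large that the discs of radius $2\lambda^{-1/2}$ centred in $K$ lie in $D$. For $x\in K$, Plancherel's theorem gives
\begin{align}
\int|W_n|^2\,d\xi&=\frac{4\pi^2}{N}\int|\psi_n(x+z)|^2g_N(z)^2\,dz,\label{P0}\\
\int|\xi|^2|W_n|^2\,d\xi&=\frac{4\pi^2}{N^2}\int\big|\nabla_z\big(\psi_n(x+z)g_N(z)\big)\big|^2\,dz.\label{P1}
\end{align}
Since $\int_D|\nabla\psi_n|^2dx=E_n\leq CN$, the integral of \eqref{P1} over $x\in K$ is at most $CN^{-2}(E_n+\lambda)\leq C/N$. Dropping the restriction $|\xi|<b$ therefore changes the sum in \eqref{zero} by at most $C\|a\|_\infty/b^2$. By \eqref{P0}, the unrestricted sum equals
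\[
\frac{4\pi^2}N\sum_{n\leq N}c_n\int_D(a*g_N^2)\,|\psi_n|^2\,dx=4\pi^2S_N(a)+o(1),
\]
because $a*g_N^2\to a$ uniformly. We conclude that $\limsup_NS_N(a)\leq C\|a\|_\infty/b^2$, and $b$ is arbitrary.
\end{proof}

\begin{proof}[Proof of \eqref{key}]
We work in a chart, holding $\xi$ or $\omega$ fixed when differentiating in $x\in M_N$. An integration by parts in \eqref{W} shows that
\[
\nabla_xW_n-\ii\lambda\xi W_n=-\int\psi_n(x+z)\,\nabla g_N(z)\,\e^{-\ii\lambda\xi\cdot z}\,dz .
\]
At a fixed point $(x,\xi)$, both $W_n$ and the components of this vector are inner products in $L^2(M)$ of $\psi_n$ with functions independent of $n$. Bessel's inequality yields
\begin{equation}\label{bessel}
\sum_{n\leq N}|W_n|^2\leq2,\qquad\sum_{n\leq N}|\nabla_xW_n-\ii\lambda\xi W_n|^2\leq C\lambda .
\end{equation}
The first bound gives $|f_N|\leq b^2$.

Differentiating \eqref{W} under the integral sign, we get $-\Delta_xW_n=E_nW_n$. Hence $\Div_x\Im(\overline{W_n}\,\nabla_xW_n)=0$, and the current
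\[
J_N(x,\omega)=\frac1\lambda\sum_{n\leq N}c_n\int_0^b\Im\big(\overline{W_n}\,\nabla_xW_n\big)(x,s\omega)\,ds
\]
satisfies $\Div_xJ_N=0$. Replacing $\nabla_xW_n$ by $\ii\lambda s\omega W_n$ in this formula produces exactly $\omega f_N$. By \eqref{bessel} and Cauchy--Schwarz, the error is
\[
|J_N-\omega f_N|\leq Cb\,\lambda^{-1/2}.
\]
Every compact subset of $M$ lies in $M_N$ for large $N$. Therefore $Xf_N=\Div_x(\omega f_N-J_N)$ tends to zero in distributions.
\end{proof}

\end{document}
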